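\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{hyperref}

\newcommand{\FF}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cflm}{CFL^-}
\newcommand{\spinc}{\mathrm{Spin}^c}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fx}{\mathfrak x}
\newcommand{\fy}{\mathfrak y}
\newcommand{\lk}{\mathrm{lk}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title[Surgeries from a single link Floer complex]{Cables, large surgeries and the Heegaard Floer homology of rational homology spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In this paper, we show that the Heegaard Floer homology of any rational homology sphere obtained by surgery on a link $L\subset S^3$ is, in each $\spinc$ structure, the homology of one filtration level of the link Floer complex of an explicit satellite of $L$. The formula contains no flip maps, higher homotopies or mapping cones. As a consequence, $HF^-$ and the correction terms of every rational homology sphere can be computed by counting empty rectangles in an ordinary grid diagram.
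\end{abstract}
\maketitle

\section{Introduction}
Let $L\subset S^3$ be an oriented link with $h$ components and an integral framing $\Lambda$, which we identify with its linking matrix. The link Floer complex $\cflm(L)$ is filtered by an affine lattice $\HH(L)\subset\QQ^h$, so each $s\in\HH(L)$ determines a subcomplex $\fA(L,s)$. When all of the framings are large, these subcomplexes compute the Heegaard Floer homology of the surgery $S^3_\Lambda(L)$, one $\spinc$ structure $[s]$ at a time. For other framings, the general surgery formula needs a good deal of additional data.

The aim of this paper is to dispense with that data by changing the link. As far as Heegaard Floer homology can tell, every surgery which gives a rational homology sphere is a large surgery on a satellite of $L$. We work over $\FF=\ZZ/2$ throughout. Our main theorem is:

\begin{thm}\label{main}
Suppose that $\det\Lambda\neq0$, and let $R\subset\HH(L)$ be a set of representatives for the $\spinc$ structures on $S^3_\Lambda(L)$. There is an $h$-component link $L'\subset S^3$ such that, for every $t\in R$,
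$$HF^-\big(S^3_\Lambda(L),[t]\big)\ \cong\ H_*\big(\fA(L',(w_1t_1,\dots,w_ht_h))\big)$$
as graded $\FF[U]$-modules, up to a computable shift. The component $L'_i$ is obtained from $L_i$ by cabling at most twice, with total winding number $w_i$, and then possibly taking the connected sum with a positive torus knot.
\end{thm}

There is no hypothesis on $L$, and $\Lambda$ may be indefinite. The satellite is specified in Section \ref{theorems}. It is simplest for $\pm1$ surgery on a link with vanishing linking numbers, and every integer homology sphere has such a presentation. Write $-2H_L(s)$ for the highest degree of a non-torsion class in $H_*(\fA(L,s))$, and normalise $HF^-(S^3)$ to have its generator in degree zero.

\begin{thm}\label{spheres}
Let $Y$ be obtained by surgery on a link $L$ with vanishing linking numbers, with framing $+1$ on $h_+$ components and $-1$ on the other $h_-$. Choose $g\geq1$ so that each component bounds a Seifert surface of genus at most $g$ missing the others, and choose an odd $p\geq2g+1$. Form $L'$ by replacing
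\begin{itemize}
\item each $(+1)$-framed component $K$ by the cable $K_{p,p+1}$, and
\item each $(-1)$-framed component $K$ by $K_{p,1-p}\,\#\,T(2p^2,2p^2+1)$.
\end{itemize}
Then
$$HF^-_*(Y)\cong H_{*-\sigma}\big(\fA(L',0)\big),\qquad d(Y)=\sigma-2H_{L'}(0),$$
where $\sigma=\tfrac14(h_+-h_-)(p^2-1)+h_-\,p^2(p^2+1)$.
\end{thm}

The right-hand sides of these formulae are elementary. Take a grid diagram of size $n$ for $L'$, and form the free $\FF[U_1,\dots,U_n]$-module on its $n!$ states. Let the differential count empty rectangles, weighted by the $O$-markings they contain. With its Alexander filtration, this complex is a model for $\cflm(L')$ \cite{MOS,MOST}. Hence:

\begin{cor}\label{grid}
For every rational homology sphere $Y$ there is a grid diagram of a link in $S^3$ such that each $HF^-(Y,\mathfrak s)$ is the homology of one Alexander filtration level of the grid complex.
\end{cor}

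Since $HF^-$ determines $HF^+$, $\widehat{HF}$ and the correction term, these are obtained as well.

\subsection{Motivation}
The bordered invariant of the complement of a knot in $S^3$ is determined by the knot Floer complex \cite{LOT}. Hockenhull \cite{Hoc} described the bordered-sutured invariant of a link complement in terms of holomorphic polygons. His stated goal was to extend the result for knots to links, so that Floer homology could be computed for gluings from link Floer complexes alone.

The general tool now available is the link surgery formula of Manolescu and Ozsv\'ath \cite{MO}, which Zemke \cite{Zem} has turned into a bordered theory. Besides $\cflm(L)$, it takes as input a flip map for each component and a system of higher homotopies between these, all defined by counting polygons. In special cases this data can be pinned down algebraically; see, for instance, \cite{CZZ} for two-component $L$-space links. In general it can be computed by the method of Manolescu, Ozsv\'ath and Thurston \cite{MOT}, which involves domains on a grid far more complicated than rectangles, and a choice of formal complex structure to count them. The nice diagrams of Sarkar and Wang \cite{SW} give a simple count, but for $\widehat{HF}$.

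Theorem \ref{main} shows that, for rational homology spheres, link Floer complexes in $S^3$ do suffice once cables are allowed:

\begin{cor}\label{determine}
Suppose that $L$ and $L^*$ have the same linking numbers, and that corresponding iterated cables of them have filtered homotopy equivalent complexes $\cflm$. Then
$$HF^-(S^3_\Lambda(L),[t])\cong HF^-(S^3_\Lambda(L^*),[t])$$
as absolutely graded $\FF[U]$-modules, for all $t$ and all $\Lambda$ with $\det\Lambda\ne0$.
\end{cor}

Other gluings are covered too. Any compact, connected, oriented three-manifold with torus boundary is an integral surgery on a link in the solid torus. Gluing such manifolds to the boundary tori of the exterior of $L$ therefore gives a surgery on a satellite of $L$, and Theorem \ref{main} applies whenever the result is a rational homology sphere. In two respects we fall short of the goal of \cite{Hoc}: we do not recover the bordered multi-module itself, and we prove nothing when $b_1>0$.

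We sketch the idea for a knot $K$ with framing $n>0$. Put $q=pn+1$ for large $p$. By a lemma of Gordon \cite{Gor}, $pq$-surgery on the cable $K_{p,q}$ is the connected sum of a lens space and $S^3_{q/p}(K)$. As $q/p$ is close to $n$, the latter has the Floer homology of $S^3_n(K)$ in most $\spinc$ structures. On the other hand, the cable has genus $pq/2+O(p)$. So $pq$-surgery on it, which need not be large, behaves as a large surgery in the central $\spinc$ structures. When $n<0$ the same argument gives a large negative surgery, and we convert this into a large positive one by adding a torus knot. For links we treat the components in turn, and the relevant signs are those of the pivots of $\Lambda$.

Several of these steps have precursors. The reducible surgery on a cable was used by Wu \cite{Wu} to compute the invariants $V_i$ of cables, and Hom, Lidman and Zufelt \cite{HLZ} studied reducible surgeries through the mapping cone formula. For a knot, the fact that a cable remembers $p$ periods of the bordered invariant is visible in the cabling construction of Hanselman and Watson \cite{HW}; see \cite{Zha} for a recent cabling formula based on the surgery formula. The regions in Section \ref{corners} are among those considered by Alfieri \cite{Alf}. Finally, replacing a surgery curve by its cables is the principle behind the Reshetikhin--Turaev invariants, and appears in Floer theory in Chen's lasagna modules \cite{Che}.

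\subsection{Organisation}
In Section \ref{algebra} we fix notation, recall the large surgery theorem, and describe the effect of adding a torus knot. In Section \ref{diagrams} we follow $\spinc$ structures and Thurston norms through a cabling. In Section \ref{cones} we use the surgery formula for knots to find two moves on a framed link which preserve Floer homology in a given $\spinc$ structure. These are combined in Section \ref{theorems}. The link surgery formula is never used.

\section{Algebraic background}\label{algebra}

\subsection{Framed links}
Let $X(L,\Lambda)$ be the result of attaching two-handles to $B^4$ along $(L,\Lambda)$. The handles give a basis $e_1,\dots,e_h$ of its second homology with $e_i\cdot e_j=\Lambda_{ij}$, and we use the dual basis to identify its second cohomology with $\ZZ^h$. Let $\Lambda_i$ denote the $i$th column of $\Lambda$, and put
$$\HH(L):=\prod_{i=1}^h\Big(\ZZ+\tfrac12\lk(L_i,L-L_i)\Big).$$
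For $s\in\HH(L)$, let $\fx_s$ be the $\spinc$ structure on $X(L,\Lambda)$ with
$$c_1(\fx_s)=2s-(\Lambda_1+\dots+\Lambda_h).$$
Every $\spinc$ structure arises from exactly one $s$. We write $[s]$ for the restriction of $\fx_s$ to the boundary. This identifies $\spinc(S^3_\Lambda(L))$ with $\HH(L)/\Lambda\ZZ^h$.

We write $M\doteq M'$ if two graded $\FF[U]$-modules become isomorphic after a shift in grading which can be computed from the linking matrices, lattice points and integer parameters involved. In particular, the shift does not otherwise depend upon the links. For a rational homology sphere, the graded modules $HF^+$ and $HF^-$ determine one another, so a relation between two such manifolds may be proved in either version.

\subsection{Large surgeries}
The complex $\cflm(L)$ of \cite{OSlinks} is free over $\FF[U_1,\dots,U_h]$, has homology $HF^-(S^3)$, and carries an Alexander filtration by $\HH(L)$. We let $\fA(L,s)$ be the subcomplex of elements whose filtration is at most $s$ in every co-ordinate. All of the $U_i$ act in the same way on its homology.

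\begin{thm}[The large surgery theorem of \cite{MO}]\label{large}
Fix $L$ and $s\in\HH(L)$, and let $\Lambda$ give every component framing $N$. If $N$ is sufficiently large, then
$$HF^-(S^3_\Lambda(L),[s])\doteq H_*(\fA(L,s)).$$
\end{thm}

The shift is the degree of a cobordism map. In \cite{MO} the modules are completed with respect to $U$, which loses nothing since they are graded and finitely generated.

\subsection{Corners and torus knots}\label{corners}
Let $K$ be an oriented knot in a rational homology sphere $Z$, and let $C=CFK^\infty(Z,K,\mathfrak z)$ for some $\mathfrak z\in\spinc(Z)$. This has two filtrations $(i,j)$. The difference $j-i$ is the Alexander grading, normalised symmetrically, and takes values in a single coset of $\ZZ$ in $\QQ$. For $a$ in this coset there are quotient complexes
$$A(C,a):=C\{\max(i,j-a)\geq0\},\qquad D(C,a):=C\{\min(i,j-a)\geq0\}.$$
We call $g>0$ a \emph{bound} for $K$ if $\widehat{HFK}(Z,K)$ is supported in Alexander gradings between $-g$ and $g$.

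Let $T_l$ denote the torus knot $T(2l,2l+1)$. The complex of $K\#T_l$ is $C\otimes CFK^\infty(T_l)$, by the K\"unneth formula of \cite{OSrational}.

\begin{lem}\label{corner}
Let $g$ be a bound for $K$, and suppose that $l\geq g+|a|$. Then the complex $A(C\otimes CFK^\infty(T_l),a)$ is quasi-isomorphic to $D(C,a)$ with its grading lowered by $l(l+1)$.
\end{lem}
\begin{proof}
Passing to a reduced model, we may assume that $C$ has a filtered $\FF$-basis with $|j-i|\leq g$. By \cite{OSlens}, the complex of $T_l$ is a staircase. It has generators $y_0,\dots,y_{2l-1}$ of degree zero at the points
$$(i_r,j_r)=\Big(\tfrac12r(r+1),\ \tfrac12(2l-1-r)(2l-r)\Big),$$
and generators $z_1,\dots,z_{2l-1}$ at $(i_r,j_{r-1})$, with $\partial z_r=y_{r-1}+y_r$. Sending each $y_r$ to $1$ and each $z_r$ to $0$ gives a quasi-isomorphism $\pi:C\otimes CFK^\infty(T_l)\to C$.

Put $S_r=C\{i<-i_r,\ j<a-j_r\}$. The subcomplex $\{i<0,\ j<a\}$ of the tensor product is the mapping cone of the first map in
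$$0\to\bigoplus_r(S_{r-1}\cap S_r)\to\bigoplus_rS_r\to\sum_rS_r\to0.$$
This sequence is exact: since $i_r$ increases and $j_r$ decreases, the set of $r$ for which $S_r$ contains a given basis element is an interval. By the five lemma, $\pi$ induces a quasi-isomorphism from $A(C\otimes CFK^\infty(T_l),a)$ to $C/\sum_rS_r$.

Let $b=l(l+1)/2$, so that $(i_{l-1},j_{l-1})=(b-l,b)$ and $(i_l,j_l)=(b,b-l)$. Then $S_r\subset C\{j<a-b\}$ for $r<l$, and $S_r\subset C\{i<-b\}$ for $r\geq l$. Every basis element satisfies $|j-a-i|\leq l$, so these inclusions are equalities for $r=l-1$ and $r=l$. Therefore
$$C\Big/\sum_rS_r=C\{\min(i,j-a)\geq-b\},$$
and multiplication by $U^b$ identifies $D(C,a)$ with this complex.
\end{proof}

\section{Diagrams}\label{diagrams}

\subsection{Cabling a surgery diagram}
\begin{defn}
Fix $(L,\Lambda)$, a point $s\in\HH(L)$, an index $k$ and an odd integer $p\geq3$. Put $n=\Lambda_{kk}$. The \emph{$p$-cabling of $(L,\Lambda,s)$ at $k$} is the triple $(L',\Lambda',s')$ in which:
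\begin{itemize}
\item $L'_k$ is the $p$-stranded $(p,pn+1)$-cable of $L_k$, with framing $p(pn+1)$;
\item $s'_k=ps_k$; and
\item the other components, framings and co-ordinates of $s$ are unchanged.
\end{itemize}
\end{defn}
As $p$ is odd, $s'$ lies in $\HH(L')$.

Let $(\hat L,\hat\Lambda)$ be obtained from $(L,\Lambda)$ by adding a $(-p)$-framed meridian $m$ of $L_k$. We use the same letter for a new component and the homology class of its handle, so $m\cdot e_k=1$. When $\det\Lambda\neq0$, let $G\in H_2(X(L,\Lambda);\QQ)$ be the class with $G\cdot e_j=\delta_{jk}$. The following is Gordon's lemma \cite{Gor}, with the $\spinc$ structures identified.

\begin{lem}\label{kirby}
Suppose that $\det\Lambda\ne0$. Then $S^3_{\Lambda'}(L')$ is the connected sum of $S^3_{\hat\Lambda}(\hat L)$ and $p$-surgery on the unknot. There is a $\spinc$ structure $\fy$ on $X(\hat L,\hat\Lambda)$ such that:
\begin{enumerate}
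\item $[s']$ is the sum of the boundary restriction of $\fy$ and a $\spinc$ structure on the lens space depending only upon $p$;
\item $\fy$ restricts to $[s]$ on $S^3_\Lambda(L)$; and
\item $\langle c_1(\fy),m-G\rangle=-2\langle s,G\rangle$.
\end{enumerate}
\end{lem}
\begin{proof}
Add a split $p$-framed unknot $u$ to $\hat L$, and call the resulting four-manifold $W$. Slide $m$ over $u$. This gives a $0$-framed unknot $m'$ of class $m+u$, which still clasps $L_k$ once and forms the torus link $T(2,2p)$ with $u$. Each component of this torus link is the $(p,1)$-cable of a meridian of the other. The diagram thus consists of $L$, a $0$-framed meridian $m'$ of $L_k$, and the $(p,1)$-cable $u$ of a meridian of $m'$.

Now slide the $p$ strands of $u$ over $L_k$ so as to free them from $m'$. Then $u$ becomes the $(p,pn+1)$-cable of a push-off of $L_k$, with framing $p+p^2n$. The disc bounded by $m'$ now meets only $L_k$. Further slides over $m'$ therefore split off $L_k\cup m'$ as a Hopf link, without changing the framed link formed by the other components. So $W$ is the connected sum of $X(L',\Lambda')$ and an $S^2$-bundle over $S^2$, which proves the first assertion.

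The handles of $X(L',\Lambda')$ are orthogonal to $e_k$ and $m'$. Their classes differ from $e_j$ (for $j\neq k$) and $-u$ by multiples of these two classes. They are therefore
$$e'_j=e_j-\Lambda_{jk}m'\quad(j\neq k),\qquad e'_k=pe_k-pn\,m'-u.$$
Define $\tau:H_2(W)\to\QQ$ by $\tau(e_j)=s_j$ and $\tau(m)=\tau(u)=0$. Put $w=pe_k+\sum_{j\ne k}e_j$, and
$$c(y):=2\tau(y)-(w-u)\cdot y\qquad\text{for }y\in H_2(W).$$
On $X(L,\Lambda)$, the class $c$ is the first Chern class of $\fx_{s-\frac12(p-1)\Lambda_k}$. Also $c(m)=-p$ and $c(u)=p$. So $c$ is characteristic, and determines a $\spinc$ structure on $W$. Its restriction $\fy$ to $X(\hat L,\hat\Lambda)$ satisfies (2).

We have $\tau(e'_j)=s'_j$ for all $j$, and $w-u$ differs from $\sum_je'_j$ by a multiple of $m'$. Hence $c(e'_j)=2s'_j-\sum_i\Lambda'_{ij}$, which gives (1). Finally, $m-G$ is orthogonal to $w$ and $u$, which gives (3).
\end{proof}

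\subsection{Thurston norms}
\begin{defn}\label{regular}
We call an index $k$ \emph{regular} for $(L,\Lambda)$ if both $\Lambda$ and the matrix obtained by deleting its $k$th row and column are non-singular. To a regular index we associate:
\begin{itemize}
\item the rational homology sphere $Z$ given by surgery on $L-L_k$, and the knot $K\subset Z$ given by $L_k$;
\item the class $F=\sum_jf_je_j\in H_2(X(L,\Lambda);\QQ)$ with $f_k=1$ and $F\cdot e_j=0$ for $j\neq k$;
\item the numbers $\nu=F\cdot F\neq0$ and $a(s)=\langle s,F\rangle$; and
\item the Thurston norm $x$ of the class $\varphi\in H^1(Z-K;\QQ)$ which is $1$ on the meridian of $K$.
\end{itemize}
\end{defn}
Here $\nu$ is the framing of $K$ as a rational number, and
$$a(s+\Lambda_k)=a(s)+\nu,\qquad\langle c_1(\fx_s),F\rangle=2a(s)-\nu.$$
It will be important that $Z$, $K$, $a(s)$ and $\fx_s|_Z$ do not depend upon $\Lambda_{kk}$. By Ni's theorem (\cite{Ni}; see also \cite[Section 2]{NW}), the number $(x+1)/2$ is a bound for $K$.

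\begin{lem}\label{norms}
Suppose that $k$ is regular.
\begin{enumerate}
\item We have $x\leq\|(f_1,\dots,f_h)\|_L$, where $\|\cdot\|_L$ is the Thurston seminorm on $H^1(S^3-L;\RR)=\RR^h$.
\item The number $(x/|\nu|+1)/2$ is a bound for the meridian of $L_k$, viewed as a knot in $S^3_\Lambda(L)$.
\item If $p\nu+1\neq0$, then $k$ is regular for the $p$-cabling at $k$, and the associated data satisfy
$$\nu'=p(p\nu+1),\qquad a'(s')=p\,a(s),\qquad x'\leq px+\big(1-\tfrac1p\big)|\nu'|.$$
\end{enumerate}
\end{lem}
\begin{proof}
The class $(f_1,\dots,f_h)$ takes the value $F\cdot e_j$ on the $j$th framing curve, so it is the restriction of $\varphi$. A norm-minimising surface dual to a multiple of it can be chosen to meet the $j$th boundary torus, for $j\neq k$, in copies of the framing curve. Capping these off with discs proves (1).

The meridian of $L_k$ is isotopic in $S^3_\Lambda(L)$ to the core of the $k$th surgery. This core has exterior $Z-K$, and its meridian is the $k$th framing curve, on which $\varphi$ takes the value $\nu$. This proves (2).

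For (3), the new class $F'$ has coefficients $f'_k=1$ and $f'_j=pf_j$ for $j\ne k$, from which the two equations follow. The exterior of the cable is the union of the exterior of $K$, on which $\varphi'=p\varphi$, and a cable space. The latter is Seifert fibred over an annulus with one cone point of order $p$. Its fibre is the new framing curve, on which $\varphi'$ takes the value $\nu'\neq0$. So, for suitable $d>0$, the class $d\varphi'$ is dual in the cable space to a horizontal surface of Euler characteristic $-d|\nu'|(1-1/p)$. Gluing this to a norm-minimising surface for $dp\varphi$ gives the inequality.
\end{proof}

\section{Mapping cones and changes of framing}\label{cones}

\subsection{The surgery formula for a knot}
We recall the formula of Ozsv\'ath and Szab\'o \cite[Theorem 6.1]{OSrational} in the notation of Definition \ref{regular}. The description of its $\spinc$ structures and gradings in terms of the two-handle cobordism may be found in \cite{OSinteger} for null-homologous knots, and in \cite{HL} in general.

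For $s\in\HH(L)$, put $C_s=CFK^\infty(Z,K,\fx_s|_Z)$, $A_s=A(C_s,a(s))$ and $B_s=C_s\{i\geq0\}$. Let $v:A_s\to B_s$ be the projection. Let $h:A_s\to B_{s+\Lambda_k}$ be the projection to $C_s\{j\geq a(s)\}$ followed by the flip map. All we need to know about the flip map is that it is a homogeneous, $U$-equivariant homotopy equivalence.

\begin{thm}[\cite{OSrational}]\label{cone}
If $k$ is regular, then $HF^+(S^3_\Lambda(L),[s])$ is isomorphic to the homology of the mapping cone of
$$v+h:\bigoplus_{r\in\ZZ}A_{s+r\Lambda_k}\longrightarrow\bigoplus_{r\in\ZZ}B_{s+r\Lambda_k}.$$
The isomorphism respects absolute gradings when each $B_{s'}$ is shifted by the degree $(c_1^2-2\chi-3\,\mathrm{sign})/4$ of the $k$th two-handle cobordism in the $\spinc$ structure $\fx_{s'}$.
\end{thm}

We only use this when almost all of the cone cancels.

\begin{lem}\label{collapse}
Suppose that $k$ is regular, let $g$ be a bound for $K$, and write $a=a(s)$.
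\begin{enumerate}
\item If $\nu>0$ and $|a|\leq|\nu|-g$, then $HF^+(S^3_\Lambda(L),[s])\doteq H_*(A(C_s,a))$.
\item If $\nu<0$ and $|a|\leq|\nu|-g$, then $HF^+(S^3_\Lambda(L),[s])\doteq H_*(D(C_s,a))$.
\item If $|\langle c_1(\fx_s),F\rangle|\leq|\nu|-2g$, then $HF^+(S^3_\Lambda(L),[s])\doteq HF^+(Z,\fx_s|_Z)$.
\end{enumerate}
\end{lem}
\begin{proof}
This is the usual truncation argument (cf.\ \cite{OSinteger}). Write $A_r$ and $B_r$ for the summands indexed by $s+r\Lambda_k$. On $A_r$, the map $v$ is a quasi-isomorphism if $a+r\nu\geq g$, and $h$ is one if $a+r\nu\leq-g$.

In case (1), the grading shifts tend to $+\infty$ quadratically in $r$, so the cone is finite-dimensional in each degree. The terms $A_r,B_r$ for $r\geq1$ form a subcomplex, as do the terms $A_r,B_{r+1}$ for $r\leq-1$. Filtering by $r$ shows that both are acyclic, and the quotient is $A_0$.

In case (2), the terms $A_0,B_0,B_1$ form a subcomplex. The quotient is an increasing union of finite extensions of the acyclic cones of $v:A_r\to B_r$ for $r\leq-1$ and of $h:A_r\to B_{r+1}$ for $r\geq1$. So it is acyclic. As the flip map is a homotopy equivalence, the subcomplex is quasi-isomorphic to the cone of the first map in the exact sequence
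$$0\to A(C_s,a)\to C_s\{i\geq0\}\oplus C_s\{j\geq a\}\to D(C_s,a)\to0.$$

In case (3), we have $|2a-\nu|\leq|\nu|-2g$. If $\nu>0$ then $g\leq a\leq\nu-g$, so (1) applies and $v:A_0\to B_0$ is a quasi-isomorphism. If $\nu<0$ then $\nu+g\leq a\leq-g$, so (2) applies and $h:A_0\to B_1$ is a quasi-isomorphism. Either way we are left with the homology of $B_0$. In every case the grading shift is determined by that of $B_0$.
\end{proof}

\subsection{Two moves}
The first move changes the link by a cabling.

\begin{prop}\label{cablemove}
Suppose that $\det\Lambda\neq0$, and let $(L',\Lambda',s')$ be the $p$-cabling of $(L,\Lambda,s)$ at $k$. For all sufficiently large odd $p$, we have $\det\Lambda'\ne0$ and
$$HF^+(S^3_{\Lambda'}(L'),[s'])\doteq HF^+(S^3_\Lambda(L),[s]).$$
If $k$ is regular, it is enough that $|p\nu+1|\geq2|a(s)|+x+|\nu|$.
\end{prop}
\begin{proof}
Let $g^*$ be a bound for $m\subset S^3_\Lambda(L)$, and suppose that
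\begin{equation}\label{dualbound}
2|\langle s,G\rangle|\leq|p+G\cdot G|-2g^*.
\end{equation}
This holds for all large $p$. For the component $m$ of $\hat L$, the class of Definition \ref{regular} is $m-G$, and its square is $-p-G\cdot G\neq0$. So this component is regular. By parts (2) and (3) of Lemma \ref{kirby}, Lemma \ref{collapse}(3) gives
$$HF^+(S^3_{\hat\Lambda}(\hat L),\fy|_\partial)\doteq HF^+(S^3_\Lambda(L),[s]).$$
Connected sum with a lens space changes each $\spinc$ summand only by a shift, equal to a correction term of the lens space. The first claim now follows from Lemma \ref{kirby}(1).

If $k$ is regular then $G=F/\nu$, and we may take $2g^*=x/|\nu|+1$ by Lemma \ref{norms}(2). Multiplying \eqref{dualbound} by $|\nu|$ gives the stated inequality.
\end{proof}

The second move makes one framing large and positive.

\begin{prop}\label{framemove}
Suppose that $k$ is regular, that $g$ is a bound for $K$, and that $|a(s)|\leq|\nu|-g$. Fix an integer $l\geq g+|a(s)|$. Let $L^\circ=L$ if $\nu>0$, and let $L^\circ$ be obtained by replacing $L_k$ with $L_k\#T_l$ if $\nu<0$. Let $\Lambda^\circ$ be obtained from $\Lambda$ by replacing $\Lambda_{kk}$ with $N$. If
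$$\nu+N-\Lambda_{kk}\geq|a(s)|+g+2l^2,$$
then $HF^+(S^3_\Lambda(L),[s])\doteq HF^+(S^3_{\Lambda^\circ}(L^\circ),[s])$.
\end{prop}
\begin{proof}
The manifold $Z$, the structure $\fx_s|_Z$ and the number $a=a(s)$ are the same for both framed links, and $\nu^\circ=\nu+N-\Lambda_{kk}$. The genus of $T_l$ is less than $2l^2$, so $g+2l^2$ is a bound for the new knot. Hence Lemma \ref{collapse}(1) applies to $(L^\circ,\Lambda^\circ)$.

If $\nu>0$, both sides are thus the homology of $A(C_s,a)$. If $\nu<0$, the left-hand side is the homology of $D(C_s,a)$ by Lemma \ref{collapse}(2), and the right-hand side is that of $A(C_s\otimes CFK^\infty(T_l),a)$. These agree by Lemma \ref{corner}.
\end{proof}

The hypothesis of the second move usually fails for the link we start with. The point is that the first move always brings it about.

\begin{prop}\label{bothmoves}
Suppose that $k$ is regular, and that $p\geq3$ is odd and satisfies
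\begin{equation}\label{pbound}
|p\nu+1|\geq2|a(s)|+x+\max(1,|\nu|).
\end{equation}
Then the conclusion of Proposition \ref{cablemove} holds. Moreover,
$$g':=\tfrac12\big(px+(p-1)|p\nu+1|+1\big)$$
is a bound for the cable, and $|a'(s')|\leq|\nu'|-g'$.
\end{prop}
\begin{proof}
The first assertion is immediate, and $g'$ is a bound by Lemma \ref{norms}(3). By the same lemma,
$$2\big(|\nu'|-g'-|a'(s')|\big)=p\big(|p\nu+1|-x-2|a(s)|\big)+\big(|p\nu+1|-1\big),$$
and both terms on the right are non-negative by \eqref{pbound}.
\end{proof}

\section{Statement and proof of theorems}\label{theorems}
We can now give the precise form of the main theorem. We say that a statement holds for \emph{successively large} values of a list of integers if it holds whenever each of them exceeds a bound depending upon the given data and the earlier ones. Let $\Lambda_{\geq k}$ be the submatrix $(\Lambda_{ij})_{i,j\geq k}$, and put $\Delta_k=\det\Lambda_{\geq k}$ and $\Delta_{h+1}=1$.

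\begin{thm}\label{precise}
Suppose that $\Delta_1,\dots,\Delta_h$ are all non-zero, and let $R\subset\HH(L)$ be finite. Given integers $p_1,l_1,\dots,p_h,l_h$ with each $p_k$ odd, form $L'$ by replacing each $L_k$ with its $(p_k,p_k\Lambda_{kk}+1)$-cable, and taking the connected sum of this cable with $T(2l_k,2l_k+1)$ whenever $\Delta_k/\Delta_{k+1}<0$. For successively large $p_1,l_1,\dots,p_h,l_h$, we have
$$HF^-(S^3_\Lambda(L),[t])\doteq H_*\big(\fA(L',(p_1t_1,\dots,p_ht_h))\big)\qquad\text{for all }t\in R.$$
\end{thm}
\begin{proof}
Let $L^k$ be the link in which only the first $k$ components have been replaced. Let $\Lambda^k(N)$ be its linking matrix with framing $N$ on these $k$ components and the original framings on the rest. Put $t^k=(p_1t_1,\dots,p_kt_k,t_{k+1},\dots,t_h)$. We show by induction on $k$ that, for successively large $p_1,l_1,\dots,p_k,l_k,N$,
\begin{equation}\label{induction}
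HF^+(S^3_\Lambda(L),[t])\doteq HF^+\big(S^3_{\Lambda^k(N)}(L^k),[t^k]\big)\qquad\text{for all }t\in R.
\end{equation}
There is nothing to prove when $k=0$. Suppose that the parameters up to $l_{k-1}$ have been fixed so that \eqref{induction} holds for $k-1$ and all large $N$. We must choose $p_k$ and $l_k$ independently of $N$.

Deleting the $k$th row and column of $\Lambda^{k-1}(N)$ leaves a matrix of the form
$$\begin{pmatrix}NI+P&Q\\Q^T&\Lambda_{\geq k+1}\end{pmatrix},$$
where $P$ and $Q$ do not depend upon $N$. For large $N$ it is invertible, and its inverse converges to the block-diagonal matrix with blocks $0$ and $\Lambda_{\geq k+1}^{-1}$. Consider the data of Definition \ref{regular} for the index $k$ of $(L^{k-1},\Lambda^{k-1}(N))$. As $N\to\infty$, the coefficients $f_j$ converge, and $\nu$ converges to the Schur complement $\Delta_k/\Delta_{k+1}\neq0$. So $k$ is regular for large $N$, and the numbers $a(t^{k-1})$ are bounded. The link $L^{k-1}$ does not depend upon $N$, so $x$ is bounded as well, by Lemma \ref{norms}(1).

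It follows that every sufficiently large odd $p_k$ satisfies \eqref{pbound} for all large $N$ and all $s=t^{k-1}$ with $t\in R$. We may also assume that $p_k\nu+1$ has the sign of $\Delta_k/\Delta_{k+1}$. Fix such a $p_k$. By Proposition \ref{bothmoves}, the $p_k$-cabling at $k$ preserves the Floer homology in question, takes $t^{k-1}$ to $t^k$, and satisfies $|a'(t^k)|\leq|\nu'|-g'$.

The quantities $\nu'$, $g'$ and $a'(t^k)$ are again bounded as $N\to\infty$. So every sufficiently large $l_k$ satisfies $l_k\geq g'+|a'(t^k)|$ for all large $N$. With $l_k$ fixed, Proposition \ref{framemove} allows us to change the $k$th framing to $N$, once $N$ is large. The resulting framed link is $(L^k,\Lambda^k(N))$, which completes the induction.

When $k=h$, the right-hand side of \eqref{induction} concerns surgery on $L'$ with framing $N$ on every component, where $N$ is as large as we please. The theorem follows from Theorem \ref{large}.
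\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If some $\Delta_k$ vanishes, we first apply Proposition \ref{cablemove} to each component in turn, with odd parameters $q_1,\dots,q_h$. Writing $E$ for the diagonal matrix with these entries, the new linking matrix is $E(\Lambda+E^{-1})E$. Each principal minor of $\Lambda+E^{-1}$ is a non-zero polynomial in $1/q_1,\dots,1/q_h$, and so does not vanish for successively large $q_i$. Theorem \ref{precise} then applies to the cabled link, and gives the result with $w_i=p_iq_i$. The grading shift is a sum of degrees of cobordism maps, correction terms of lens spaces, and the shifts of Lemma \ref{corner}, so it is computable.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{grid} and \ref{determine}]
Every rational homology sphere is $S^3_\Lambda(L)$ for some framed link with $\det\Lambda\neq0$, and a filtered homotopy equivalence identifies the homology of corresponding filtration levels. This gives Corollary \ref{grid}.

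For Corollary \ref{determine}, note that the parameters above are subject only to parity conditions and lower bounds. We may therefore make the same choices for $L$ and $L^*$, and the grading shifts then agree. By the connected sum formula of \cite{OSlinks}, the complex $\cflm(L')$ is determined by that of the underlying iterated cable of $L$. So the right-hand sides in Theorem \ref{main} agree too.
\end{proof}

We finish with the explicit formula for homology spheres.

\begin{proof}[Proof of Theorem \ref{spheres}]
We follow the proof of Theorem \ref{precise} with $t=0$. All linking numbers vanish, so at the $k$th step $F=e_k$, $\nu=\pm1$ and $a=0$. The given Seifert surface for $L_k$ misses the satellites of the other components, so $x\leq2g-1\leq p-2$. Thus
$$|p\nu+1|\geq p-1\geq x+1,$$
and \eqref{pbound} holds with $p_k=p$. When $\nu=-1$ we have $g'\leq(p-1)^2$, so we may take $l_k=p^2$. This shows that $HF^-(Y)\doteq H_*(\fA(L',0))$.

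The shift $\sigma$ depends only upon $h_+$, $h_-$ and $p$, so we may compute it when $L$ is an unlink. Then $Y=S^3$ and $L'$ is a split union of knots, and so $\sigma=2H_{L'}(0)=\sum_k2H_{L'_k}(0)$. From their staircases, both $T(p,p+1)$ and $T(p-1,p)$ have $H(0)=(p^2-1)/8$. A $(+1)$-framed component therefore contributes $(p^2-1)/4$.

For a $(-1)$-framed component, let $C$ be the complex of $T(p,1-p)$, the mirror of $T(p-1,p)$. By duality, the tower in $H_*(D(C,0))$ begins in degree $(p^2-1)/4$. By Lemma \ref{corner},
$$-2H_{L'_k}(0)=\tfrac14(p^2-1)-p^2(p^2+1).$$
Summing over the components gives the stated value of $\sigma$.
\end{proof}

\begin{thebibliography}{MOST07}

\bibitem[Alf19]{Alf}
Antonio Alfieri.
\newblock Upsilon-type concordance invariants.
\newblock {\em Algebr. Geom. Topol.}, 19, 2019.

\bibitem[Che22]{Che}
Daren Chen.
\newblock Floer lasagna modules from link Floer homology.
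\newblock Preprint, 2022.

\bibitem[CZZ26]{CZZ}
Daren Chen, Ian Zemke, and Hugo Zhou.
\newblock The link surgery modules of 2-component L-space links.
\newblock arXiv:2601.00253, 2026.

\bibitem[Gor83]{Gor}
Cameron McA. Gordon.
\newblock Dehn surgery and satellite knots.
\newblock {\em Trans. Amer. Math. Soc.}, 275:687--708, 1983.

\bibitem[HL24]{HL}
Matthew Hedden and Adam Simon Levine.
\newblock A surgery formula for knot Floer homology.
\newblock {\em Quantum Topol.}, 15, 2024.

\bibitem[HLZ15]{HLZ}
Jennifer Hom, Tye Lidman, and Nicholas Zufelt.
\newblock Reducible surgeries and Heegaard Floer homology.
\newblock {\em Math. Res. Lett.}, 22, 2015.

\bibitem[Hoc18]{Hoc}
Thomas Hockenhull.
\newblock Holomorphic polygons and the bordered Heegaard Floer homology of link complements.
\newblock arXiv:1802.02443, 2018.

\bibitem[HW23]{HW}
Jonathan Hanselman and Liam Watson.
\newblock Cabling in terms of immersed curves.
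\newblock {\em Geom. Topol.}, 27, 2023.

\bibitem[LOT18]{LOT}
Robert Lipshitz, Peter Ozsv\'ath, and Dylan Thurston.
\newblock Bordered Heegaard Floer homology.
\newblock {\em Mem. Amer. Math. Soc.}, 254, 2018.

\bibitem[MO10]{MO}
Ciprian Manolescu and Peter Ozsv\'ath.
\newblock Heegaard Floer homology and integer surgeries on links.
\newblock arXiv:1011.1317, 2010.

\bibitem[MOS09]{MOS}
Ciprian Manolescu, Peter Ozsv\'ath, and Sucharit Sarkar.
\newblock A combinatorial description of knot Floer homology.
\newblock {\em Ann. of Math.}, 169:633--660, 2009.

\bibitem[MOST07]{MOST}
Ciprian Manolescu, Peter Ozsv\'ath, Zolt\'an Szab\'o, and Dylan Thurston.
\newblock On combinatorial link Floer homology.
\newblock {\em Geom. Topol.}, 11:2339--2412, 2007.

\bibitem[MOT09]{MOT}
Ciprian Manolescu, Peter Ozsv\'ath, and Dylan Thurston.
\newblock Grid diagrams and Heegaard Floer invariants.
\newblock arXiv:0910.0078, 2009.

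\bibitem[Ni09]{Ni}
Yi Ni.
\newblock Link Floer homology detects the Thurston norm.
\newblock {\em Geom. Topol.}, 13:2991--3019, 2009.

\bibitem[NW14]{NW}
Yi Ni and Zhongtao Wu.
\newblock Heegaard Floer correction terms and rational genus bounds.
\newblock {\em Adv. Math.}, 267:360--380, 2014.

\bibitem[OS05]{OSlens}
Peter Ozsv\'ath and Zolt\'an Szab\'o.
\newblock On knot Floer homology and lens space surgeries.
\newblock {\em Topology}, 44:1281--1300, 2005.

\bibitem[OS08a]{OSlinks}
Peter Ozsv\'ath and Zolt\'an Szab\'o.
\newblock Holomorphic disks, link invariants and the multi-variable Alexander polynomial.
\newblock {\em Algebr. Geom. Topol.}, 8:615--692, 2008.

\bibitem[OS08b]{OSinteger}
Peter Ozsv\'ath and Zolt\'an Szab\'o.
\newblock Knot Floer homology and integer surgeries.
\newblock {\em Algebr. Geom. Topol.}, 8:101--153, 2008.

\bibitem[OS11]{OSrational}
Peter Ozsv\'ath and Zolt\'an Szab\'o.
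\newblock Knot Floer homology and rational surgeries.
\newblock {\em Algebr. Geom. Topol.}, 11:1--68, 2011.

\bibitem[SW10]{SW}
Sucharit Sarkar and Jiajun Wang.
\newblock An algorithm for computing some Heegaard Floer homologies.
\newblock {\em Ann. of Math.}, 171:1213--1236, 2010.

\bibitem[Wu16]{Wu}
Zhongtao Wu.
\newblock A cabling formula for the $\nu^+$ invariant.
\newblock {\em Proc. Amer. Math. Soc.}, 144, 2016.

\bibitem[Zem21]{Zem}
Ian Zemke.
\newblock Bordered manifolds with torus boundary and the link surgery formula.
\newblock arXiv:2109.11520, 2021.

\bibitem[Zha26]{Zha}
Chen Zhang.
\newblock Cabling formula and colored knot Floer homology.
\newblock arXiv:2610.09201, 2026.

\end{thebibliography}
\end{document}
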